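\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wh}[1]{\widehat{#1}}

\title{Low-Dimensional Representations of Mapping Class Groups and Their Restrictions to Torelli Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible representations of the mapping class group of a compact surface of genus $g\geq 3$ in dimension less than $6^{\lfloor g/3\rfloor}$ over $\C$, and less than $2^{\lfloor g/3\rfloor}$ in positive characteristic. All of them factor through $Sp_{2g}(\Z)$. Hence the dimension of a faithful representation, or of a nontrivial unitary one, is at least exponential in $g$. This work is motivated by the linearity problem for mapping class groups.
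\end{abstract}

\section{Introduction}

Mapping class groups have been studied since the work of Dehn and Nielsen, and their linear representations describe the local systems on moduli spaces of curves. Let $S$ be a compact connected oriented surface of genus $g$, and let $\Mod(S)$ be the group of isotopy classes of orientation-preserving diffeomorphisms which fix $\partial S$ pointwise. Capping the boundary with discs and acting on homology gives a surjection $\Mod(S)\to Sp_{2g}(\Z)$, whose kernel is the Torelli group $\I(S)$ (see \cite{FM}). Every rational representation of $Sp_{2g}$ therefore gives a representation of $\Mod(S)$, and for a fixed highest weight its dimension is polynomial in $g$. The other familiar irreducible representations, such as those of the finite groups $Sp_{2g}(p)$ over $\C$ and the quantum representations, have exponential dimension. One is led to ask whether anything lies in between.

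\begin{problem}\label{prob}
Classify the irreducible representations of $\Mod(S)$ whose dimension is less than exponential in $g$. In particular, decide whether $\Mod(S)$ can have a faithful representation, or a nontrivial unitary representation, of polynomial dimension.
\end{problem}

In \cite{BB}, Bigelow and Budney prove that the mapping class group of the closed surface of genus $2$ is linear. Suppose now that $g\geq 3$. In \cite{Funar}, Funar shows that complex representations of dimension at most $\sqrt{g+1}$ have finite image. Franks and Handel \cite{FH} and Korkmaz \cite{Ko} show that those of dimension less than $2g$ are trivial. Korkmaz also proves that the symplectic representation is the only nontrivial one of dimension $2g$, and that no representation of dimension at most $3g-3$ is faithful. For large $g$, Kasahara \cite{Ka} treats dimension $2g+1$, and Kaufmann, Salter, Zhang, and Zhong \cite{KSZZ} extend the classification to dimension $3g-3$. In \cite{Br}, Brevidelli shows that for $g\geq7$ a faithful representation has dimension at least $4g-3$. To our knowledge these are the best results on Problem \ref{prob}, and all of the bounds are at most linear in $g$. Exponential bounds are known for permutation representations and for finite quotients, by Berrick, Gebhardt, and Paris \cite{BGP} and by Kielak and Pierro \cite{KP}.

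Here we approach Problem \ref{prob} with a method from the theory of finite symplectic groups. In \cite[Section 7]{SF}, building on work of Guralnick and Tiep \cite{GT}, Schaeffer Fry studies a module for $Sp_{2n}(2^a)$ through abelian subgroups generated by commuting transvections. Their characters are labelled by quadratic forms, and a small module can involve only forms of small rank. She combines this with Clifford theory in a parabolic subgroup, where one fixed vector for a normal unipotent subgroup makes that subgroup act trivially on an irreducible module. We replace transvections by Dehn twists about disjoint curves, and unipotent radicals by disc-pushing subgroups.

Throughout, $\F$ is an algebraically closed field of characteristic $\ell\geq0$, with $\F=\C$ if $\ell=0$. We put
\[
D=\begin{cases}6^{\lfloor g/3\rfloor}, & \ell=0,\\ 2^{\lfloor g/3\rfloor}, & \ell>0.\end{cases}
\]
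A \emph{cut system} is a set of pairwise disjoint simple closed curves with connected complement, and $T_a$ is the Dehn twist about $a$. Our first theorem is the analogue of the statement that small modules have small rank.

\begin{theorem}\label{thm:lowdim}
Let $S$ have genus $g\geq3$, and let $V$ be an $\F\Mod(S)$-module with $\dim V<D$. Then:

A) $\prod_{a\in A}(T_a-1)$ annihilates $V$ for every cut system $A$ with $\lfloor g/3\rfloor$ curves.

B) The twist about any nonseparating curve acts unipotently on $V$.
\end{theorem}

Our main result classifies the irreducible modules in this range.

\begin{theorem}\label{thm:main}
Let $S$ have genus $g\geq3$, and let $V$ be an irreducible $\F\Mod(S)$-module with $\dim V<D$. Then $\I(S)$ acts trivially on $V$, and one of the following holds:
\begin{enumerate}
\item $\ell=0$, and $V$ is obtained from an irreducible rational representation of $Sp_{2g}(\C)$;
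\item $\ell>0$, and $V$ is obtained from an irreducible module for the finite group $Sp_{2g}(\ell)$.
\end{enumerate}
Conversely, all of these modules are irreducible for $\Mod(S)$.
\end{theorem}

Note that the exponential order of $D$ is best possible. For $\ell\neq3$, the group $Sp_{2g}(3)$ has an irreducible Weil module of dimension $(3^g-1)/2$, on which transvections are not unipotent. For $\ell=3$ one may use the Weil modules of $Sp_{2g}(2)$, which have dimension less than $4^g$. We do not determine the best base for the exponential.

We also obtain the following statements about modules which need not be irreducible.

\begin{theorem}\label{thm:faithful}
Let $S$ have genus $g\geq3$, and let $V$ be an $\F\Mod(S)$-module with $\dim V<D$. Then $\I(S)$ acts unipotently on $V$. In particular, $V$ is not faithful.
\end{theorem}

\begin{theorem}\label{thm:complex}
Let $S$ have genus $g\geq3$, and let $D=6^{\lfloor g/3\rfloor}$.
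\begin{enumerate}
\item Every nontrivial unitary representation of $\Mod(S)$ has dimension at least $D$.
\item If $d^2\leq D$, then every homomorphism $\Mod(S)\to PU(d)$ is trivial.
\item If $g\geq12$, then the three smallest dimensions of irreducible complex representations of $\Mod(S)$ are $1$, $2g$, and $2g^2-g-1$.
\item Suppose that $S$ is closed and $d^2\leq D$. If the isomorphism class of an irreducible representation $\sigma\colon\pi_1(S)\to GL_d(\C)$ is fixed by $\Mod(S)$, then $\sigma$ is trivial.
\end{enumerate}
\end{theorem}

Part (4) may be compared with the theorem of Landesman and Litt \cite{LL}, which assumes only that $\sigma$ has a finite orbit, but requires $d<\sqrt{g+1}$. We note that Theorem \ref{thm:faithful} does not decide whether $\Mod(S)$ is linear. Theorems \ref{thm:lowdim}--\ref{thm:faithful} also apply to pure mapping class groups of punctured surfaces, since these are quotients of the groups above.

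Section \ref{sec:prelim} collects the known results that we need, and Theorem \ref{thm:lowdim} is proved in Section \ref{sec:lowdim}. In Section \ref{sec:reduction} we show that disc-pushing subgroups act unipotently, which reduces the problem to surfaces with one boundary component. In Section \ref{sec:torelli} we treat the Torelli group of a subsurface and then the whole Torelli group, proving Theorems \ref{thm:main} and \ref{thm:faithful}. Theorem \ref{thm:complex} is proved in Section \ref{sec:complex}.

\section{Some Preliminary Observations}\label{sec:prelim}

All surfaces are compact, connected, and oriented, and all curves are simple closed curves. If $\Sigma'$ is a subsurface of $\Sigma$, then $\Mod(\Sigma')$ maps to $\Mod(\Sigma)$ by extension by the identity, and we use the same symbol for its image. For a cut system $A$ in $\Sigma$, we write $\Sigma_A$ for the complement of an open regular neighbourhood of $A$. Its genus is $|A|$ less than that of $\Sigma$. Note that $\Mod(\Sigma_A)$ contains $T_c$ for every curve $c$ disjoint from $A$, and also for $c\in A$. In the group algebra we put
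\[
t_a=T_a-1,\qquad t_A=\prod_{a\in A}t_a,
\]
where the factors commute and $t_\emptyset=1$.

A curve $y$ is \emph{dual} to $a\in A$ if it meets $a$ transversally in one point and misses the other curves of $A$. Replacing $a$ by $y$ then gives another cut system. By the change of coordinates principle \cite[Section 1.3]{FM}, $\Mod(\Sigma)$ is transitive on the isotopy classes of cut systems of a given size, and $\Mod(\Sigma_A)$ is transitive on the isotopy classes of curves dual to a given $a\in A$.

All modules are finite-dimensional. A group acts \emph{unipotently} on a module if some power of its augmentation ideal annihilates the module. Equivalently, it acts trivially on the quotients of a finite filtration. This property passes to subquotients, extensions, and tensor products. We will often use the following elementary case of Clifford theory.

\begin{lemma}\label{lem:clifford}
Let $N$ be a normal subgroup of a group $G$, and let $M$ be an irreducible $G$-module. If $N$ fixes a nonzero vector of $M$, then $N$ acts trivially on $M$.
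\end{lemma}

\subsection{Some Relevant Generating Sets}

\begin{lemma}\label{lem:standard}
Let $\Sigma$ be a surface of genus $h$.
\begin{enumerate}
\item If $h\geq2$, then $\Mod(\Sigma)$ is generated by twists about nonseparating curves.
\item If $h\geq3$, then $\Mod(\Sigma)$ is perfect.
\item If $h\geq3$, then every complex representation of $\Mod(\Sigma)$ of dimension less than $2h$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
See \cite[Corollary 4.16 and Section 5.1]{FM} for (1) and (2), and \cite{FH,Ko} for (3).
\end{proof}

The next lemma is a well-known reformulation of the standard generating set.

\begin{lemma}\label{lem:arc}
Let $\Sigma$ have genus at least $2$. Let $\alpha$ be a properly embedded arc such that the surface $\Sigma'$ obtained by cutting along $\alpha$ is connected. If $y$ is a nonseparating curve meeting $\alpha$ transversally in one point, then $\Mod(\Sigma)$ is generated by $\Mod(\Sigma')$ and $T_y$.
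\end{lemma}
\begin{proof}
Let $\partial_1,\dots,\partial_n$ be the boundary components. Choose disjoint nonseparating curves $e_0,\dots,e_n$ such that $e_{i-1}$, $e_i$, and $\partial_i$ bound a pair of pants $P_i$, with the $P_i$ having disjoint interiors. Choose a curve $c$ meeting each $e_i$ once. The generating set of \cite[Corollary 4.16]{FM} may be taken to consist of $T_c$, twists about the $e_i$, and twists about curves outside all of the $P_i$.

Up to a diffeomorphism of $\Sigma$ and a renumbering of the $\partial_i$, there are two possibilities for $(\alpha,y)$. If the ends of $\alpha$ lie on one boundary component, we may assume that $\alpha$ is the arc in $P_1$ separating $e_0$ from $e_1$, and that $y=c$. Otherwise we may assume that $\alpha$ joins $\partial_1$ to $\partial_2$ inside $P_1\cup P_2$, crossing $e_1$ once and missing $c$, and that $y=e_1$. In both cases every generating curve other than $y$ misses $\alpha$.
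\end{proof}

We also need the fact that the Torelli group is generated by subgroups of small support. It is due to Church and Putman \cite[Section 4]{CP}, building on work of Putman \cite{Pu}; see also \cite[Section 4]{CEP}.

\begin{theorem}\label{thm:CP}
Let $S$ have genus $g\geq3$ and one boundary component. There are subsurfaces $S_J$, indexed by the nonempty subsets $J\subseteq\{1,\dots,g\}$, with the following properties. Each $S_J$ has genus $|J|$ and one boundary component. If $J\subseteq J'$, then $S_J\subseteq S_{J'}$ up to isotopy. The subgroups $\I(S_J)$ with $|J|=3$ generate $\I(S)$.
\end{theorem}

\subsection{Other Notes on $\Mod(\Sigma)$ and $Sp_{2g}(\Z)$}\label{sec:notes}

Let $\Sigma$ have genus at least $2$, let $\partial$ be a boundary component, and let $\wh\Sigma$ be obtained by capping $\partial$ with a disc with centre $p$. The map $\Mod(\Sigma)\to\Mod(\wh\Sigma)$ is surjective, and its kernel $\pi$ is the \emph{disc-pushing subgroup} of $\partial$. By \cite[Section 4.2]{FM}, there is a central extension
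\[
1\to\langle T_\partial\rangle\to\pi\to\pi_1(\wh\Sigma,p)\to1,
\]
and conjugation by $\Mod(\Sigma)$ induces the natural action on $\pi_1(\wh\Sigma,p)$. A simple loop at $p$ lifts, up to inversion, to $T_yT_{y'}^{-1}$. Here $y$ and $y'$ are the two push-offs of the loop, so that $y$, $y'$, and $\partial$ bound a pair of pants.

For $g\geq2$, we will use two facts about $Sp_{2g}(\Z)$. By superrigidity \cite{BMS,Ma}, every finite-dimensional complex representation agrees on a subgroup of finite index with a rational representation of $Sp_{2g}(\C)$. By a theorem of Mennicke \cite{Me}, the normal closure of the $m$th power of an elementary transvection is the principal congruence subgroup of level $m$.

\section{Low-Dimensional Representations of $\Mod(S)$}\label{sec:lowdim}

In this section we establish Theorem \ref{thm:lowdim}. Say that a $\Mod(\Sigma)$-module $M$ has \emph{twist rank at most $k$} if $t_AM=0$ for every cut system $A$ in $\Sigma$ with more than $k$ curves. This property passes to subquotients. It also passes to the restriction to a subsurface, since a cut system in a subsurface is a cut system in $\Sigma$.

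Twist rank plays the role of the rank of a quadratic form in \cite{GT,SF}. The definition is also reminiscent of the vanishing of cross-effects for polynomial functors (see \cite{DV}), and commuting subgroups supported on disjoint subsurfaces are a basic tool in \cite{FH,Ko}.

\begin{proof}[Proof of Theorem \ref{thm:lowdim}(A)]
Let $r=\lfloor g/3\rfloor$. Choose disjoint subsurfaces $\Sigma_1,\dots,\Sigma_r$ of $S$, each of genus $3$ with one boundary component. Then $V$ is a module for $\Gamma=\Mod(\Sigma_1)\times\dots\times\Mod(\Sigma_r)$. Each composition factor for $\Gamma$ is an outer tensor product $W_1\otimes\dots\otimes W_r$ of irreducible modules. By Lemma \ref{lem:standard}, a nontrivial $W_i$ has dimension at least $2$, and at least $6$ if $\ell=0$. As $\dim V<D$, some $W_i$ is trivial.

Let $I_i$ be the augmentation ideal of $\F\Mod(\Sigma_i)$, and consider the ideal $J=I_1\otimes\dots\otimes I_r$ of $\F\Gamma$. We have just seen that $J$ annihilates every composition factor, so a power of $J$ annihilates $V$. But $I_i/I_i^2\cong H_1(\Mod(\Sigma_i);\F)=0$, so $J^2=J$. Hence $JV=0$.

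Now choose a nonseparating curve $a_i$ in each $\Sigma_i$. These curves form a cut system $A$ with $t_A\in J$, so $t_AV=0$. Every cut system of size $r$ is equivalent to this one, and the result follows.
\end{proof}

Thus $V$ has twist rank at most $\lfloor g/3\rfloor-1$.

\begin{proof}[Proof of Theorem \ref{thm:lowdim}(B)]
Let $a$ be nonseparating, and let $W$ be the sum of the generalized eigenspaces of $T_a$ for eigenvalues other than $1$. Suppose that $W\neq0$. Among the cut systems $A$ containing $a$ with $t_AW\neq0$, choose one of largest size. By part (A), $S_A$ has genus at least $2$.

If $c$ is a nonseparating curve in $S_A$, then $A\cup\{c\}$ is a cut system, so $t_ct_AW=0$. By Lemma \ref{lem:standard}(1), $\Mod(S_A)$ acts trivially on $t_AW$, and in particular $T_a$ does. This is impossible, since $0\neq t_AW\subseteq W$ and $t_a$ is invertible on $W$.
\end{proof}

\section{A Basic Reduction}\label{sec:reduction}

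We next show that a disc-pushing subgroup has a fixed vector on any nonzero module of small twist rank. The vector will be found in a minimal family of the following kind.

Let $M$ be a $\Mod(\Sigma)$-module and let $j\geq0$. A \emph{system of size $j$} in $M$ is a family of subspaces $M_A$, indexed by the isotopy classes of cut systems with $j$ curves, such that:
\begin{itemize}
\item[(S1)] $\gamma M_A=M_{\gamma A}$ for all $\gamma\in\Mod(\Sigma)$;
\item[(S2)] $\Mod(\Sigma_A)$ acts trivially on $M_A$;
\item[(S3)] $t_yM_A\subseteq M_{A'}$ whenever $A'$ is obtained from $A$ by replacing a curve with a dual curve $y$.
\end{itemize}
By (S1), if one of the $M_A$ is nonzero then all of them are. In that case we call the system nonzero.

\begin{lemma}\label{lem:system}
Let $\Sigma$ have genus at least $k+2$, and let $M\neq0$ have twist rank at most $k$. Then $M$ contains a nonzero system of size at most $k$.
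\end{lemma}
\begin{proof}
Let $j\leq k$ be the largest size of a cut system $A$ with $t_AM\neq0$, and put $M_A=t_AM$ for $|A|=j$. Condition (S1) is clear. By maximality, $t_cM_A=0$ for every nonseparating curve $c$ in $\Sigma_A$, so (S2) follows from Lemma \ref{lem:standard}(1). If $y$ is dual to $a\in A$, then $t_yt_AM\subseteq t_yt_{A\setminus\{a\}}M$, which is (S3).
\end{proof}

\begin{proposition}\label{prop:push}
Let $\Sigma$ have genus at least $k+2$, and let $\pi$ be the disc-pushing subgroup of a boundary component $\partial$. Let $M$ be a $\Mod(\Sigma)$-module of twist rank at most $k$. Then $\pi$ acts unipotently on $M$, and trivially if $M$ is irreducible.
\end{proposition}
\begin{proof}
Passing to composition factors, we may assume that $M$ is irreducible. By Lemma \ref{lem:clifford}, it is enough to find a nonzero vector fixed by $\pi$. Choose a nonzero system $(M_A)$ of least possible size $j$, so that $j\leq k$. If $j=0$, we are done by (S2). So assume that $j\geq1$.

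Let $A$ be a cut system of size $j$, let $a\in A$, and put $B=A\setminus\{a\}$. Let $y$ and $y'$ be disjoint curves, both dual to $a$, which together with $\partial$ bound a pair of pants $P$. We call $x=T_yT_{y'}^{-1}\in\pi$ a \emph{crossing element} for $(A,a)$.

We first claim that if $v\in M_A$, then $z=(x-1)v$ is fixed by $\Mod(\Sigma_B)$. By (S3), we have $t_yv\in M_{B\cup\{y\}}$ and $t_{y'}v\in M_{B\cup\{y'\}}$. By (S2), both vectors are therefore fixed by $\Mod(\Sigma^\circ)$, where $\Sigma^\circ$ is the closure of $\Sigma_B\setminus P$. This group contains $T_y$ and $T_{y'}$. Hence $T_{y'}^{-1}v=v-t_{y'}v$, and
\[
z=t_yv-t_{y'}v.
\]
Thus $z$ is fixed by $\Mod(\Sigma^\circ)$.

On the other hand, $x$ pushes the capping disc across $a$ exactly once. So $x(a)$ is obtained by sliding $a$ over $\partial$, and it can be isotoped off $a$. Since $xv\in M_{B\cup\{x(a)\}}$, condition (S2) shows that $T_a$ fixes $xv$. It also fixes $v$, and hence it fixes $z$.

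Now $\Sigma^\circ$ is obtained from $\Sigma_B$ by cutting along the arc in $P$ which has both ends on $\partial$ and separates $y$ from $y'$. The curve $a$ meets this arc once. By Lemma \ref{lem:arc}, $\Mod(\Sigma^\circ)$ and $T_a$ generate $\Mod(\Sigma_B)$, which proves the claim.

For each cut system $B$ of size $j-1$, let $M'_B$ be the span of all vectors $(x-1)v$, where $A=B\cup\{a\}$ is a cut system of size $j$, $v\in M_A$, and $x$ is a crossing element for $(A,a)$. We show that $(M'_B)$ is a system. Condition (S1) is clear, and (S2) is the claim above.

To check (S3), take $z=(x-1)v$ as before, and let $w$ be dual to a curve $b$ of the cut system $B$. A regular neighbourhood $R$ of $P\cup a$ is a torus with two boundary components, one of which is $\partial$. So $R$ is attached to the rest of $\Sigma_B$ along a single curve, and $\Sigma_B\setminus R$ is connected. There is therefore a curve $w'$ which is dual to $b\in B$ and misses $R$. Choose $\gamma\in\Mod(\Sigma_B)$ with $\gamma w'=w$. Since $\gamma$ fixes $z$, and $T_{w'}$ commutes with $x$, we obtain
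\[
t_wz=\gamma\,t_{w'}z=\gamma\,(x-1)\,t_{w'}v.
\]
Let $A'$ and $B'$ be obtained from $A$ and $B$ by replacing $b$ with $w'$. Then $t_{w'}v\in M_{A'}$, and $x$ is a crossing element for $(A',a)$. Hence $t_wz\in\gamma M'_{B'}=M'_{\gamma B'}$. As $\gamma B'$ is obtained from $B$ by replacing $b$ with $w$, this is (S3).

By the minimality of $j$, the system $(M'_B)$ is zero. Fixing $A$, we conclude that for every $a\in A$, every crossing element for $(A,a)$ acts trivially on $M_A$.

Finally, $\wh\Sigma\setminus A$ is connected. So $\pi_1(\wh\Sigma,p)$ is generated by the loops which miss $A$, together with one simple loop for each $a\in A$ which crosses $a$ once and misses the other curves of $A$. By Section \ref{sec:notes}, $\pi$ is therefore generated by elements of $\Mod(\Sigma_A)$ and crossing elements. All of these fix $M_A\neq0$ pointwise, and the proof is complete.
\end{proof}

\begin{theorem}[Reduction Theorem]\label{thm:reduction}
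Let $S$ have genus $g\geq3$, and let $V$ be an irreducible $\F\Mod(S)$-module with $\dim V<D$. Then the action on $V$ factors through the mapping class group of the closed surface obtained by capping $\partial S$. Consequently, it suffices to prove Theorem \ref{thm:main} when $S$ has exactly one boundary component.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:lowdim}(A), $V$ has twist rank at most $k=\lfloor g/3\rfloor-1$, and $g\geq k+2$. So Proposition \ref{prop:push} allows us to cap the boundary components one at a time. A module for the closed surface can then be inflated to the surface with one boundary component. All of these maps are surjective and commute with the maps to $Sp_{2g}(\Z)$.
\end{proof}

\section{Restrictions of Irreducible Representations to Torelli Subgroups}\label{sec:torelli}

In this section $S$ has genus $g$ and one boundary component, and $V$ is an irreducible $\F\Mod(S)$-module of twist rank at most $k$, where
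\[
k\geq1\qquad\hbox{and}\qquad g\geq3k+3.
\]
Our aim is to show that $\I(S)$ acts trivially on $V$.

View $S$ as a regular neighbourhood of a chain $c_1,\dots,c_{2g}$, in which consecutive curves meet once and all other pairs are disjoint. Let $N_r$ be a regular neighbourhood of $c_1\cup\dots\cup c_r$, chosen so that these subsurfaces are nested. Then $N_{r-1}$ is obtained from $N_r$ by cutting along an arc which meets $c_r$ once. The subsurface $F_h:=N_{2h}$ has genus $h$ and one boundary component, while $N_{2h+1}$ has genus $h$ and two boundary components.

For $h<g$, let $G_h$ be the mapping class group of the closure of $S\setminus F_h$. It commutes with $\Mod(F_h)$ and contains $T_{c_r}$ for all $r\geq2h+2$. Finally, put
\[
m=2k+3\qquad\hbox{and}\qquad F=F_m.
\]

\subsection{The Torelli Group of a Subsurface}

\begin{theorem}\label{thm:local}
The group $\I(F)$ acts unipotently on $V$.
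\end{theorem}
\begin{proof}
Let $\U$ be the set of vectors annihilated by some power of the augmentation ideal of $\I(F)$. This is the largest $\I(F)$-submodule of $V$ on which the action is unipotent. We will show that $\U$ is a nonzero $\Mod(S)$-submodule.

By Lemma \ref{lem:system}, $V$ contains a nonzero system $(V_A)$ of size at most $k$. Since $g-m\geq k$, we may choose $A$ outside $F$. Then $\Mod(F)$ fixes $V_A$ pointwise, so $\U\neq0$. Moreover, $\U$ is invariant under $\Mod(F)$ and $G_m$, since both groups normalize $\I(F)$.

Now let $\Sigma=N_{2m+1}$, and let $\pi$ be the disc-pushing subgroup of one of its two boundary components. The capped surface $\wh\Sigma$ is $F$ with a collar attached, so $\Mod(\Sigma)=\pi\cdot\Mod(F)$. Let $J$ be the augmentation ideal of $\F\pi$. As $\Sigma$ has genus $m\geq k+2$, Proposition \ref{prop:push} gives $J^nV=0$ for some $n$. Hence there is a well-defined map
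\[
(\F\pi/J^n)\otimes\U\longrightarrow V,\qquad x\otimes u\longmapsto xu.
\]
It is a homomorphism of $\Mod(F)$-modules, where $\Mod(F)$ acts on $\pi$ by conjugation.

The group $\I(F)$ centralizes the boundary twist in $\pi$ and acts trivially on $H_1(\wh\Sigma)=H_1(F)$. By the central extension in Section \ref{sec:notes}, it therefore acts unipotently on $J/J^2\cong H_1(\pi;\F)$. Each $J^i/J^{i+1}$ is a quotient of $(J/J^2)^{\otimes i}$, so $\I(F)$ acts unipotently on $\F\pi/J^n$. It then acts unipotently on the tensor product above, and on its image. This shows that $\pi\U\subseteq\U$.

Thus $\U$ is invariant under $\Mod(N_{2m+1})$ and under $T_{c_r}\in G_m$ for $r\geq2m+2$. By repeated use of Lemma \ref{lem:arc}, these generate $\Mod(S)$. Since $V$ is irreducible, $\U=V$.
\end{proof}

\subsection{The Full Torelli Group}

Theorem \ref{thm:local} gives no bound on the length of the unipotent filtration. The next lemma lets us move down this filtration without using up the handles of $S$.

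\begin{lemma}\label{lem:shrink}
Let $u\in V$ be a nonzero vector fixed by $G_{k+3}$. Then the $\Mod(F)$-module generated by $u$ contains a nonzero vector fixed by $G_k$.
\end{lemma}
\begin{proof}
Let $i$ be the largest integer with $0\leq i\leq k$ for which there is a cut system $A$ of size $i$ in $F_{k+3+i}$ with $w:=t_Au\neq0$. We claim that $w$ is fixed by $\Mod(S_A)$. If $i=k$, this follows from the bound on the twist rank and Lemma \ref{lem:standard}(1).

Suppose that $i<k$, and write $h=k+3+i$. By the maximality of $i$, we have $t_cw=0$ for every nonseparating curve $c$ in $(F_{h+1})_A$. This surface has genus $k+4$, so $w$ is fixed by $\Mod((F_{h+1})_A)$. Also $G_h$ fixes $u$ and commutes with $t_A$, so $w$ is fixed by $T_{c_r}$ for $r\geq2h+3$. For such $r$, the curves $c_{r-1}$ and $c_r$ miss $A$ and meet each other once, so $c_r$ is nonseparating in $(N_r)_A$. Applying Lemma \ref{lem:arc} to $(N_{r-1})_A\subset(N_r)_A$ for $r=2h+3,\dots,2g$ in turn proves the claim.

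Now $A$ is a cut system of size at most $k$ in $F$, so there is some $\gamma\in\Mod(F)$ with $\gamma A\subset F_k$. The vector $\gamma w$ lies in the $\Mod(F)$-module generated by $u$. It is fixed by $\Mod(S_{\gamma A})$, which contains $G_k$.
\end{proof}

\begin{theorem}\label{thm:global}
The group $\I(S)$ acts trivially on $V$.
\end{theorem}
\begin{proof}
Let $I$ be the augmentation ideal of $\F\I(F)$. The subspaces $I^nV$ are $\Mod(F)$-submodules, and they vanish for large $n$ by Theorem \ref{thm:local}. Applying Lemma \ref{lem:system} and choosing $A\subset F_k$, we see that $V$ contains a nonzero vector fixed by $G_k$. Let $n\geq0$ be maximal such that $I^nV$ contains such a vector $v$.

Let $\tau\in\I(F_{k+3})$. Then $u=(\tau-1)v$ lies in $I^{n+1}V$ and is fixed by $G_{k+3}$. If $u$ were nonzero, Lemma \ref{lem:shrink} would contradict the choice of $n$. Hence $v$ is fixed by $\I(F_{k+3})$.

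Since $G_k$ fixes $v$, it follows that $v$ is fixed by $\I(\gamma F_{k+3})$ for every $\gamma\in G_k$. By change of coordinates, every subsurface of genus $k+3$ with one boundary component which contains $F_k$ is isotopic to some $\gamma F_{k+3}$.

Now take the subsurfaces $S_J$ of Theorem \ref{thm:CP}, moved by a diffeomorphism so that $S_{\{1,\dots,k\}}=F_k$. Any set $J$ of size $3$ lies in a set $J'$ of size $k+3$ which contains $\{1,\dots,k\}$. Then $\I(S_J)\leq\I(S_{J'})$ fixes $v$. These subgroups generate $\I(S)$, so $\I(S)$ fixes $v$, and the result follows from Lemma \ref{lem:clifford}.
\end{proof}

\subsection{Descent to $Sp_{2g}(\Z)$}

We now return to the hypotheses of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:reduction}, we may assume that $S$ has one boundary component. By Theorem \ref{thm:lowdim}(A), $V$ has twist rank at most $k=\lfloor g/3\rfloor-1$, and $g\geq3k+3$. If $k=0$, then all nonseparating twists act trivially and $V$ is trivial. Otherwise $\I(S)$ acts trivially by Theorem \ref{thm:global}.

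So $V$ affords a representation $\rho$ of $Sp_{2g}(\Z)$. The images of the nonseparating twists are transvections which generate this group, and they act unipotently by Theorem \ref{thm:lowdim}(B). Let $T$ be any one of them.

Suppose that $\ell=0$. By superrigidity, $\rho$ agrees on a subgroup of finite index with a rational representation $\rho_0$ of $Sp_{2g}(\C)$. Thus the unipotent matrices $\rho(T)$ and $\rho_0(T)$ have the same $n$th power for some $n\geq1$. Taking logarithms shows that they are equal. Hence $\rho$ is the restriction of $\rho_0$, and $\rho_0$ is irreducible.

Suppose that $\ell>0$. Then $\rho(T)^{\ell^e}=1$ for some $e\geq1$, so $\rho$ factors through $Sp_{2g}(\Z/\ell^e\Z)$ by Mennicke's theorem. The kernel of reduction modulo $\ell$ is a normal $\ell$-subgroup of this finite group. It has a nonzero fixed vector, so it acts trivially by Lemma \ref{lem:clifford}.

The converse holds because $Sp_{2g}(\Z)$ is Zariski dense in $Sp_{2g}(\C)$ and maps onto $Sp_{2g}(\ell)$.
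\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
By Theorem \ref{thm:main}, $\I(S)$ acts trivially on each composition factor of $V$. So it acts unipotently on $V$, and its image in $GL(V)$ is nilpotent. However, $\I(S)$ contains the twists about two separating curves with intersection number at least $2$, and these generate a free group of rank $2$ by \cite[Theorem 3.14]{FM}. Hence $V$ is not faithful.
\end{proof}

\section{The Case $\ell=0$}\label{sec:complex}

We finish with the statements which are particular to complex representations.

\begin{proof}[Proof of Theorem \ref{thm:complex}]
(1) In a unitary representation of dimension less than $D$, every nonseparating twist is diagonalizable, and it is unipotent by Theorem \ref{thm:lowdim}(B). So these twists act trivially, and they generate $\Mod(S)$.

(2) The group $PU(d)$ acts faithfully and unitarily by conjugation on the complex $d\times d$ matrices of trace zero. This space has dimension $d^2-1<D$, so (1) applies.

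(3) For $g\geq12$ we have $D>2g^2-g-1$. By Weyl's dimension formula, the three smallest dimensions of irreducible rational representations of $Sp_{2g}(\C)$ are $1$, $2g$, and $2g^2-g-1$. Now apply Theorem \ref{thm:main}.

(4) Remove an open disc from $S$ to obtain a surface $S'$, and let $\pi\leq\I(S')$ be its disc-pushing subgroup. The group $\Mod(S')$ acts on $\pi_1(S)$, and $\pi$ induces all of the inner automorphisms. By Schur's lemma, there is a homomorphism $\rho\colon\Mod(S')\to PGL_d(\C)$ such that
\[
\rho(\gamma)\sigma(x)\rho(\gamma)^{-1}=\sigma(\gamma x)\qquad\hbox{for all }\gamma\in\Mod(S')\hbox{ and }x\in\pi_1(S).
\]
The group $\rho(\pi)$ is the image of $\sigma(\pi_1(S))$ in $PGL_d(\C)$. By Theorem \ref{thm:faithful}, it acts unipotently on the matrices of trace zero. This action is also completely reducible, since it is a summand of $\sigma\otimes\sigma^*$ and the characteristic is $0$. Hence the action is trivial, so $\sigma$ takes scalar values and $d=1$. Thus $\sigma$ is a character of $H_1(S;\Z)$ which is invariant under $Sp_{2g}(\Z)$. The coinvariants of $Sp_{2g}(\Z)$ on $H_1(S;\Z)$ vanish, so $\sigma$ is trivial.
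\end{proof}

\end{document}
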